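\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title[Crossing vortex lines for the Ginzburg-Landau system]{Crossing vortex lines for the complex Ginzburg-Landau system in three dimensions}
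\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a planar cone is the zero set of an entire solution to the complex Ginzburg-Landau system in $\R^3$, with multiplicity one at infinity, exactly when it consists of $k$ lines at equal angles. For $k\ge2$ the corresponding saddle solution is unstable, is unique in its symmetry class up to signs, and has an energy expansion with error $o(1)$. The energy growth $4\pi r\log r$ alone forces every blow-down to be a pair of perpendicular lines. On the other hand, for every $k\ge 2$ a continuum of non-congruent solutions share the blow-down of the saddle solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the ways in which vortex lines can cross in an entire solution $u=u_1+iu_2:\R^3\to\C$ of
\begin{equation}\tag{$GL$}\label{GL}
-\Delta u=u(1-|u|^2).
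\end{equation}
The associated energy is
\[
E(u,\Omega):=\int_\Omega e(u),\qquad e(u):=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4}.
\]
We write points as $x=(x_1,x_2,z)=(s\cos\vartheta,s\sin\vartheta,z)$ and let
\[
X_k:=\{z=0,\ s^k\sin k\vartheta=0\}
\]
be the union of $k$ horizontal lines at equal angles. Caselli and Picenni \cite[Theorem 1.1]{CP26} found a symmetric solution whose zero set $\Z(u)$ is $X_2$ and which satisfies $E(u,B_r)\sim4\pi r\log r$. They asked about its stability and uniqueness, about other networks of lines, and about the other solutions with this energy growth.

Our first result contains their theorem. In it, $\gamma$ is the core energy of the planar vortex, defined in \eqref{gamma}.

\begin{theorem}\label{main}
For every $k\ge2$, \eqref{GL} has an entire solution $U_k$, symmetric in the sense of Definition \ref{def:sym}, with $|U_k|<1$, $\Z(U_k)=X_k$, and the following properties.
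\begin{enumerate}[label=$(\roman*)$]
\item There is $J_k\in\R$ such that, as $r\to\infty$,
\[
E(U_k,B_r)=2k\,r\Big(\pi\log\frac{2r}{k}+\gamma-\pi\Big)+J_k+o(1).
\]
\item $U_k$ is the only entire solution with $u_1\sin k\vartheta\ge0$, $zu_2\ge0$, $u_1\not\equiv0$ and $u_2\not\equiv0$.
\item The only symmetric entire solutions with $\Z(u)=X_k$ and $E(u,B_r)\sim2k\pi r\log r$ are $\pm U_k$ and $\pm\overline{U_k}$.
\item $U_k$ is unstable, with Morse index at least $2k-3$.
\end{enumerate}
\end{theorem}

Thus the solution of \cite{CP26} is $U_2$. It is unstable, as expected there, and its energy in $B_r$ is $4\pi r\log r+4(\gamma-\pi)r+J_2+o(1)$.

The list of cones in Theorem \ref{main} is complete among planar ones. To state this, consider the measures on $\R^3$
\[
\mu_r:=\frac{r^2e(u)(rx)}{\pi\log r}\,dx .
\]

\begin{theorem}\label{rigid}
\begin{enumerate}[label=$(\roman*)$]
\item Let $X$ be a union of $N\ge3$ distinct coplanar half-lines issuing from the origin. The following are equivalent:
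\begin{enumerate}[label=$(\alph*)$]
\item some entire solution has $\Z(u)=X$ and $E(u,B_r)\sim N\pi r\log r$;
\item some entire solution has $\mu_r\rightharpoonup\Ha\mres X$ as $r\to\infty$;
\item $N=2k$ and $X$ is a rotated copy of $X_k$.
\end{enumerate}
\item If an entire solution satisfies $E(u,B_r)\sim4\pi r\log r$, then every subsequential limit of $\mu_r$ is $\Ha$ restricted to two perpendicular lines through the origin.
\end{enumerate}
\end{theorem}

No symmetry is assumed in Theorem \ref{rigid}, and no planarity in its second part. One might therefore guess that $U_2$ is, up to congruence, the only solution with growth $4\pi r\log r$. This is false. Here two solutions are called congruent if they differ by an isometry of $\R^3$ and an orthogonal map of $\C$.

\begin{theorem}\label{family}
Let $k\ge2$. For every $a\in[0,1)$ there is an entire solution with
\[
u(0)=a,\qquad E(u,B_r)\sim2k\pi r\log r,\qquad \mu_r\rightharpoonup\Ha\mres X_k .
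\]
These solutions can be chosen pairwise non-congruent.
\end{theorem}

\subsection{A brief overview of related work}
The scalar model for Theorem \ref{main} is the saddle solution of the planar Allen-Cahn equation, constructed and shown to be unique in \cite{DFP92} and proved unstable in \cite{Sch95}. It belongs to a family of four-ended solutions in which every angle between the ends occurs \cite{KLP12}. Theorems \ref{rigid} and \ref{family} show that in codimension two a family still exists, but the angle at infinity cannot vary.

For \eqref{GL} in $\R^3$ the closest work is \cite{CP26}, from which we take the minimization among symmetric maps. Helical entire solutions were found in \cite{DDMR22}. Solutions in a cylinder with several vortex segments through one point appear in \cite{AN25}. Blow-downs of solutions with energy $O(r\log r)$ are stationary varifolds \cite{BBO01} with density in $\{1\}\cup[2,\infty)$ \cite{PS23}, but these facts allow two lines at any angle. Recently Liu and Zhao \cite{LZ26} classified the global minimizers with natural energy growth in $\R^4$. One of their steps uses the stress tensor to control the angles between limit planes. We use the same tensor for arbitrary solutions in $\R^3$, and obtain a spherical analogue of the condition of \cite{BBH94} that planar vortices are critical for the renormalized energy.

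Three questions are not settled here: the exact Morse index of $U_k$, whether the limit in Theorem \ref{rigid}$(ii)$ can depend on the subsequence, and which non-planar cones occur. For the last one, Corollary \ref{cor:eq} gives a necessary condition.

\subsection{Structure of the proof}
On maps whose components have prescribed signs, $E$ is a convex function of $(u_1^2,u_2^2)$. In Section \ref{sec:model} we build an explicit map that solves \eqref{GL} up to summable errors. In Sections \ref{sec:entire} and \ref{sec:energy} convexity lets us compare solutions with this map, which gives existence, uniqueness and the energy expansion. Negative directions for the second variation are obtained by translating different sectors of $U_k$ in different directions.

In Section \ref{sec:rigid} we show that the directions of the vortex lines follow the gradient flow of a logarithmic energy on $\Sp^2$, with $\log\log r$ as time. Theorem \ref{rigid} then reduces to finding the equilibria of this flow. Section \ref{sec:unique} proves Theorem \ref{main}$(iii)$, and Section \ref{sec:family} proves Theorem \ref{family} by continuation. The main results that we quote are stated in the appendix.

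\section{Preliminaries and notation}

We fix $k\ge2$ and allow constants to depend on it. We put $S_r:=\partial B_r$, $d_X:=\dist(\cdot,X_k)$, and
\[
P_1:=s^k\sin k\vartheta,\qquad P_2:=\tfrac12\big((|x|+z)^k-(|x|-z)^k\big),\qquad Q:=\{0<\vartheta<\pi/k,\ z>0\}.
\]
Note that $P_2$ has the sign of $z$, and that
\begin{equation}\label{logint}
\int_{S_r}(1+d_X)^{-2}\le C\log(1+r).
\end{equation}
The $k$ vertical planes $\{\sin k\vartheta=0\}$ are called \emph{walls}, and the $k$ vertical planes $\{\cos k\vartheta=0\}$ are called \emph{mirrors}.

\begin{definition}\label{def:sym}
Let $u$ satisfy $u(x_1,x_2,-z)=\overline{u(x_1,x_2,z)}$. We call $u$ \emph{symmetric} if $u\circ\mathcal R=-\overline u$ for the reflection $\mathcal R$ across each wall, and \emph{even} if $u\circ\mathcal R=u$ for the reflection $\mathcal R$ across each mirror.
\end{definition}

For $k=2$ the symmetric maps are those of \cite{CP26}. For a solution $u$ we write
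\[
V:=1-|u|^2,\qquad j(u):=u_1\nabla u_2-u_2\nabla u_1,\qquad T(u):=e(u)I-(\partial_lu\cdot\partial_mu)_{l,m}.
\]
Then $\dive j=0$, $\dive T=0$, $\operatorname{tr}T=e+V^2/2$, and
\begin{equation}\label{eqV}
-\Delta V+2|u|^2V=2|\nabla u|^2 .
\end{equation}
Let $G(t):=E(u,B_r)/r$ with $r=e^t$. Integrating $\dive(Tx)$ over $B_r$ gives the monotonicity formula and the Pohozaev inequality
\begin{equation}\label{mono}
G'(t)=\int_{S_r}|\partial_ru|^2+\frac1{2r}\int_{B_r}V^2,\qquad G(t)\le\int_{S_r}\frac12|\nabla^\top u|^2+\frac{V^2}4 .
\end{equation}
Entire solutions satisfy $|u|\le1$. Indeed, $y=(|u|^2-1)^+$ obeys $\Delta y\ge2y^2$ and hence vanishes \cite{Bre84}. Interior estimates \cite{Mor58} then give $|D^mu|\le C^{m+1}m!$ on $\R^3$ for all $m$.

Let $f(t)e^{i\alpha}$ be the planar vortex of degree one \cite{HH94}. Its profile increases from $0$ to $1$, solves $f''+f'/t-f/t^2+(1-f^2)f=0$, and has $f'(0)>0$. At infinity, $1-f=O(t^{-2})$ and $f'=O(t^{-3})$. We set
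\begin{equation}\label{gamma}
\gamma:=\lim_{R\to\infty}\Big[2\pi\int_0^R\Big(\frac{f'^2}2+\frac{f^2}{2t^2}+\frac{(1-f^2)^2}4\Big)t\,dt-\pi\log R\Big].
\end{equation}

The next estimate is of a standard type; compare \cite[Lemma 2.6]{LZ26}.

\begin{lemma}\label{lem:reg}
Let $u=\rho e^{i\varphi}$ solve \eqref{GL} in $B_R$, with $R\ge100$ and $\frac12\le\rho\le1$. Suppose that $E(u,B_R)\le MR$, where $1\le M\le\Lambda\log R$. Then
\[
|\nabla\varphi|^2+V+|\nabla V|\le C(\Lambda)MR^{-2}\quad\text{in }B_{R/16}.
\]
\end{lemma}

\begin{proof}
We have $\dive(\rho^2\nabla\varphi)=0$ and $-\Delta(1-\rho)+\rho(1+\rho)(1-\rho)=\rho|\nabla\varphi|^2$. By the maximum principle and gradient estimates on unit balls, the second equation gives
\begin{equation}\label{Vphi}
\sup_{B_{\ell/2}}(V+|\nabla V|)\le C\sup_{B_\ell}|\nabla\varphi|^2+Ce^{-c\ell}\qquad(4\le\ell\le R).
\end{equation}
The Poincar\'e inequality and De Giorgi's theorem give $[\varphi]_{C^\beta(B_{3R/4})}\le C\sqrt MR^{-\beta}$ for a universal $\beta\in(0,1)$. Since $\rho$ is uniformly Lipschitz there, Schauder estimates on unit balls give $|\nabla\varphi|^2\le CMR^{-2\beta}\le CR^{-\beta}$ in $B_{R/2}$. By \eqref{Vphi}, $[\rho^2]_{C^\beta(B_{R/4})}\le CR^{-\beta}$. Schauder estimates now apply at scale $R$ and give $|\nabla\varphi|\le C\sqrt M/R$ in $B_{R/8}$. A second use of \eqref{Vphi} ends the proof.
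\end{proof}

We use convexity in the following form, which adapts the argument of Brezis and Oswald \cite{BO86}.

\begin{lemma}\label{lem:comp}
Let $R\le\infty$ and let $\chi$ be Lipschitz with compact support in $\R^3$. On $B_R\cap\{\chi\ne0\}$, let $w,v$ be continuous $H^1$ maps of modulus at most one, with $\operatorname{sgn}w_i=\operatorname{sgn}v_i=\operatorname{sgn}P_i$ for $i=1,2$. Suppose that $w$ solves \eqref{GL}, that $\chi(w-v)\in H^1_0(B_R)$, and that
\begin{equation}\label{approx}
-\Delta v_i=(1-|v|^2+q_0+q_i)v_i\quad\text{in }\{P_i\ne0\}
\end{equation}
with bounded $q_0,q_1,q_2$. Then
\[
\int_{B_R}\chi^2D(w,v)\le C\int_{B_R}|\nabla\chi|^2|w-v|^2+\chi^2\big(q_0^2+|q_1|+|q_2|\big),
\]
where $D(w,v):=\sum_i(w_i^2+v_i^2)|\nabla\log(w_i/v_i)|^2+(|w|^2-|v|^2)^2$.
\end{lemma}

\begin{proof}
Consider a component of $\{P_i\neq0\}$, on which we may assume $P_i>0$. Put $a=w_i+\ep$ and $b=v_i+\ep$. Test the two equations with $\chi^2(a^2-b^2)/a$ and $\chi^2(a^2-b^2)/b$, which have zero trace, and subtract:
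\begin{multline*}
\int\chi^2(a^2+b^2)\Big|\nabla\log\frac ab\Big|^2+2\chi(a^2-b^2)\nabla\chi\cdot\nabla\log\frac ab\\
=\int\chi^2(a^2-b^2)\Big[(1-|w|^2)\frac{w_i}a-(1-|v|^2+q_0+q_i)\frac{v_i}b\Big].
\end{multline*}
Absorb the mixed term using $(a^2-b^2)^2\le2(w_i-v_i)^2(a^2+b^2)$. Let $\ep\to0$, by Fatou's lemma and dominated convergence, and sum over the components and over $i$. The right-hand sides add up to
\[
-\int\chi^2\Big[(|w|^2-|v|^2)^2+q_0(|w|^2-|v|^2)+\sum_iq_i(w_i^2-v_i^2)\Big],
\]
and Young's inequality gives the claim.
\end{proof}

\section{Construction of the model map}\label{sec:model}

On $\R^3\setminus X_k$ define the $0$-homogeneous map
\[
u_*=e^{i\varphi_*}:=\frac{P_1+iP_2}{|P_1+iP_2|}.
\]
If $z=s\sinh\eta$, then $\zeta=\vartheta+i\eta$ is a conformal coordinate on $\Sp^2$ and $P_2=s^k\sinh k\eta$. Therefore $u_*=\psi/|\psi|$, where $\psi=\tan(k\zeta/2)$ is a rational map of degree $k$ on $\Sp^2$. In particular $\varphi_*$ is locally harmonic in $\R^3\setminus X_k$.

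The $2k$ half-lines of $X_k$ are equivalent under reflections. In a small conical neighborhood of the positive $x_1$-axis, write $x_2+iz=d_Xe^{i\alpha}$. The function $\varphi_*-\alpha$ is single-valued, bounded and harmonic off the axis, so it is smooth. It is also odd in $x_2$ and in $z$. Hence
\begin{equation}\label{phistar}
\varphi_*=\alpha+x_2z\,h,\qquad h\text{ smooth and homogeneous of degree }-2 .
\end{equation}
Fix a smooth cutoff $\chi_0:[0,\infty)\to[0,1]$, equal to $1$ near $0$, such that $\chi_0(d_X/|x|)$ is supported in these neighborhoods. Our model is the symmetric map
\[
v:=m\,u_*,\qquad m:=1-\chi_0(d_X/|x|)\big(1-f(d_X)\big).
\]
Away from the origin it is locally Lipschitz, and $v_i/P_i$ is locally bounded below by a positive constant.

\begin{proposition}\label{prop:model}
In $\{|x|\ge1\}$ the map $v$ satisfies \eqref{approx}, and
\begin{equation}\label{qbounds}
|q_0|\le\frac C{|x|^2},\qquad|q_1|+|q_2|\le\frac C{|x|^2(1+d_X)^2},\qquad\frac{|\partial_rm|}m\le\frac C{|x|(1+d_X)^2}.
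\end{equation}
In particular $q_0\in L^2$ and $q_1,q_2\in L^1$ there. Moreover, as $r\to\infty$,
\begin{equation}\label{sphere}
\int_{S_r}e(v)=2k\Big(\pi\log\frac{2r}k+\gamma\Big)+O\Big(\frac{\log r}{r^2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
With $(c_1,c_2)=(\cos\varphi_*,\sin\varphi_*)$, equation \eqref{approx} holds for
\[
q_0=-\frac{\Delta m}m+|\nabla\varphi_*|^2-(1-m^2),\qquad q_i=-2\frac{\nabla m\cdot\nabla c_i}{m\,c_i}.
\]
Where the cutoff is identically $1$, the equation for $f$ and \eqref{phistar} give $q_0=|\nabla\varphi_*|^2-d_X^{-2}=O(|x|^{-2})$. Elsewhere each term of $q_0$ is $O(|x|^{-2})$.

Next, $\nabla m$ is supported in the conical neighborhoods. It is the sum of a radial field, which is orthogonal to $\nabla c_i$, and of $A\nabla d_X$ with $|A|\le Cm\,d_X^{-1}(1+d_X)^{-2}$. Near the $x_1$-axis $|c_1|$ and $|c_2|$ are comparable to $|x_2|/d_X$ and $|z|/d_X$. So \eqref{phistar} gives $|\nabla d_X\cdot\nabla\varphi_*|\le Cd_X|x|^{-2}|c_1c_2|$, and the second bound follows. The third follows from $\partial_rm=\chi_0f'(d_X)d_X/|x|$. Integrability follows from \eqref{logint}.

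To prove \eqref{sphere}, let $\kappa(t):=\frac12f'^2-\frac{1-f^2}{2t^2}+\frac14(1-f^2)^2$, which is $O(t^{-4})$ at infinity. On $S_r$,
\[
e(v)=\tfrac12|\nabla\varphi_*|^2+\kappa(d_X)+O\big(r^{-2}(1+d_X)^{-2}\big).
\]
We integrate over $S_r\cap\{d_X>\delta\}$ and let $\delta\to0$ with $r$ fixed. On the boundary circles either $|\psi|$ or $1/|\psi|$ equals $(1+o(1))k\delta/(2r)$. By conformal invariance, the first term contributes $2k\pi\log\frac{2r}{k\delta}+o(1)$. Near each point of $X_k\cap S_r$ the area element is $(1+O(t^2/r^2))\,t\,dt\,d\alpha$ with $t=d_X$. By \eqref{gamma}, the second term contributes $2k(\gamma+\pi\log\delta)+o(1)+O(r^{-2}\log r)$. The third is controlled by \eqref{logint}.
\end{proof}

\section{The entire solution}\label{sec:entire}

Let $\mathcal C$ be the class of entire solutions described in Theorem \ref{main}$(ii)$. If $u\in\mathcal C$, continuity forces $u_i=0$ on $\{P_i=0\}$. Analyticity and the strong maximum principle then give $\operatorname{sgn}u_i=\operatorname{sgn}P_i$ everywhere. Thus $\Z(u)=X_k$, and $|u|<1$ by \eqref{eqV}.

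\begin{lemma}\label{lem:decay}
Every $u\in\mathcal C$ satisfies $|u-u_*|+|\nabla u|+\sqrt V\le C/(1+d_X)$.
\end{lemma}

\begin{proof}
Only points with $d:=d_X(x)$ large need to be considered. Since $d^2=z^2+\dist(x,\{P_1=0\})^2$, some component $u_i$ has no zero in $B_{d/2}(x)$. Testing its equation with $\chi^2/u_i$ gives $\int V\chi^2\le\int|\nabla\chi|^2$ for $\chi\in C_c^\infty(B_{d/2}(x))$. Hence $\int_{B_{d/4}(x)}V\le Cd$, and \eqref{eqV} yields $E(u,B_{d/8}(x))\le Cd$. By Theorem \ref{A:clear}, $|u|>\frac12$ wherever $d_X$ is large. Lemma \ref{lem:reg} now gives the bounds on $\nabla u$ and $V$, as well as $|\nabla V|\le Cd_X^{-2}$.

It remains to compare the phases, and after reflections it suffices to do so in $Q$. There $u=\rho e^{i\varphi}$. Both $\varphi$ and $\varphi_*$ take values in $[0,\pi/2]$, and they agree on $\partial Q\setminus X_k$. For some constant $\ell$,
\[
|\Delta(\varphi-\varphi_*)|=\rho^{-2}|\nabla V\cdot\nabla\varphi|\le Cd_X^{-3}\quad\text{in }Q':=Q\cap\{d_X>\ell\}.
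\]
Let $L$ range over the two lines containing the horizontal edges of $Q$. Let $(d_L,\alpha_L)$ be polar coordinates around $L$ with $0<\alpha_L<\pi/2$ in $Q$, and put
\[
b:=\sum_Ld_L^{-1}\cos\big(\tfrac32(\alpha_L-\tfrac\pi4)\big).
\]
In $Q$ this function is comparable to $1/d_X$, and $-\Delta b\ge c\,d_X^{-3}$. For large $K$, the functions $\pm(\varphi-\varphi_*)-Kb$ are bounded and subharmonic in $Q'$, and nonpositive on $\partial Q'$. As $Q'$ lies in a half-space, they are nonpositive in $Q'$.
\end{proof}

\begin{proposition}\label{prop:exist}
The class $\mathcal C$ has exactly one element $U_k$, and $U_k$ is symmetric and even.
\end{proposition}

\begin{proof}
\textbf{Step 1: existence.} As in \cite[Section 3]{CP26}, minimize $E(\cdot,B_R)$ among symmetric maps equal to $v$ on $S_R$. Truncating the modulus at $1$ and replacing $w_i$ with $|w_i|\operatorname{sgn}P_i$ do not increase the energy. So there is a minimizer $w^R$ with $|w^R|\le1$ and $P_iw^R_i\ge0$. Averaging test maps over the finite symmetry group shows that $w^R$ solves \eqref{GL} in $B_R$. The strong maximum principle gives $\operatorname{sgn}w_i^R=\operatorname{sgn}P_i$.

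Apply Lemma \ref{lem:comp} with $\chi=0$ in $B_1$ and $\chi=1$ in $B_R\setminus B_2$. By Proposition \ref{prop:model}, $\int_{B_R\setminus B_2}D(w^R,v)$ is bounded independently of $R$. A subsequence of $w^R$ converges in $C^2_{\rm loc}$ to a symmetric entire solution $u$ with $P_iu_i\ge0$ and $|u|^2-|v|^2\in L^2(\R^3\setminus B_2)$. If a component of $u$ were identically zero, then $u$ would vanish on a plane, and $|u|\le\frac12$ on a slab. This contradicts the $L^2$ bound, because $|v|\to1$ as $d_X\to\infty$. Hence $u\in\mathcal C$.

\textbf{Step 2: uniqueness.} If $u,u'\in\mathcal C$, Lemma \ref{lem:decay} and \eqref{logint} give $\int_{B_{2R}}|u-u'|^2\le CR\log R$. Lemma \ref{lem:comp}, with $q_0=q_1=q_2=0$ and a standard cutoff, gives $\int_{B_R}D(u,u')\le CR^{-1}\log R$. So $u_i/u_i'$ is constant on each component of $\{P_i\ne0\}$, and it equals $1$ by Lemma \ref{lem:decay}. Finally, reflections across mirrors preserve $\mathcal C$, so its only element is even.
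\end{proof}

\subsection{Instability}
The Morse index of $u$ is the supremum of the dimensions of the spaces of compactly supported $H^1$ maps on which
\[
\mathcal Q(w):=\int|\nabla w|^2-V|w|^2+2(u\cdot w)^2
\]
is negative definite.

\begin{proof}[Proof of Theorem \ref{main}$(iv)$]
Let $u=U_k$ and $\omega=\pi/k$. For $l\in\mathbb Z/2k\mathbb Z$ let $\Pi_l$ be the half-plane $\{\vartheta=(l+\frac12)\omega\}$. Let $t_l$ be its horizontal unit tangent pointing away from the $z$-axis, and $n_l$ its unit normal in the direction of increasing $\vartheta$. Since $u$ is even, $\partial_{n_l}u=0$ on $\Pi_l$. In particular the horizontal derivatives of $u$ vanish on the $z$-axis.

Given $h\in\R^{2k}$, let $a_l$ be the horizontal vector with $a_l\cdot t_{l-1}=h_{l-1}$ and $a_l\cdot t_l=h_l$. Set $w=a_l\cdot\nabla u$ in the sector between $\Pi_{l-1}$ and $\Pi_l$. Both traces of $w$ on $\Pi_l$ equal $h_l\partial_{t_l}u$, so $w$ is Lipschitz. In each sector it solves the linearized equation. If $\chi$ is a standard cutoff between $B_R$ and $B_{2R}$, integration by parts gives
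\[
\mathcal Q(\chi w)=\int|\nabla\chi|^2|w|^2+\sum_lh_l\,(a_l-a_{l+1})\cdot n_l\int_{\Pi_l}\chi^2\,\partial_{t_l}u\cdot\partial_{n_l}^2u .
\]
The first integral is $O(R^{-1}\log R)$ by Lemma \ref{lem:decay}. On $\Pi_l$, omitting the index, \eqref{GL} gives
\[
\partial_tu\cdot\partial_n^2u=\partial_t\Big(\frac{V^2}4+\frac{|\partial_zu|^2}2-\frac{|\partial_tu|^2}2\Big)-\partial_z(\partial_tu\cdot\partial_zu).
\]
The differentiated quantities are $O(|x|^{-2})$ on $\Pi_l$. So the integral over $\Pi_l$ tends to $-A$, where $A:=\int_\R e(u)(0,0,z)\,dz>0$. From $t_{l\pm1}=\cos\omega\,t_l\pm\sin\omega\,n_l$ we get $(a_l-a_{l+1})\cdot n_l=(2h_l\cos\omega-h_{l-1}-h_{l+1})/\sin\omega$. Therefore
\[
\lim_{R\to\infty}\mathcal Q(\chi w)=\frac A{\sin\omega}\sum_lh_l\,(h_{l-1}+h_{l+1}-2h_l\cos\omega).
\]
The sum is a circulant form with eigenvalues $2(\cos\nu\omega-\cos\omega)$, $\nu\in\mathbb Z/2k\mathbb Z$. All of them are negative except those with $\nu=0,\pm1$. For large $R$ we obtain $2k-3$ negative directions.
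\end{proof}

\section{Sharp energy asymptotics}\label{sec:energy}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
Let $u=U_k$. Since $|u-v|\le C/(1+d_X)$, Lemma \ref{lem:comp} with cutoffs vanishing in $B_1$ and outside large balls shows that $D(u,v)\in L^1(\R^3\setminus B_2)$.

The smooth function $u_i$ vanishes on $\{P_i=0\}$, so $u_i/v_i$ is locally bounded away from the origin. Hence $(u_i^2-v_i^2)/v_i$ is locally Lipschitz there and vanishes on $\{P_i=0\}$. We integrate the identity
\[
|\nabla u_i|^2-|\nabla v_i|^2=u_i^2\Big|\nabla\log\frac{u_i}{v_i}\Big|^2+\nabla v_i\cdot\nabla\frac{u_i^2-v_i^2}{v_i}
\]
over $A_r:=B_r\setminus B_2$ and use \eqref{approx}. This gives
\begin{align*}
E(u,A_r)-E(v,A_r)={}&\int_{A_r}\frac12\sum_iu_i^2\Big|\nabla\log\frac{u_i}{v_i}\Big|^2+\frac{(|u|^2-|v|^2)^2}4\\
&+\frac12\int_{A_r}q_0(|u|^2-|v|^2)+\sum_iq_i(u_i^2-v_i^2)\\
&+\frac12\int_{\partial A_r}\frac{\partial_\nu m}m(|u|^2-|v|^2).
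\end{align*}
Both volume integrands lie in $L^1(\R^3\setminus B_2)$. The integral over $S_r$ is $O(r^{-1}\log r)$ by \eqref{qbounds} and \eqref{logint}. Thus $E(u,A_r)-E(v,A_r)$ has a finite limit. Integrating \eqref{sphere} in $r$ gives the expansion.
\end{proof}

\section{Rigidity of the blow-downs}\label{sec:rigid}

\subsection{The force carried by a half-line}
A \emph{blow-down sequence} consists of radii $r_n=e^{t_n}\to\infty$ and solutions $u^n$ in $B_{r_nt_n}$ with $|u^n|\le1$ and $E(u^n,B_{r_nt_n})\le Cr_nt_n^2$. We put
\[
w_n:=u^n(r_n\cdot),\qquad V_n:=1-|w_n|^2,\qquad j_n:=j(w_n),\qquad T_n:=r_n^2\,T(u^n)(r_n\cdot).
\]
We write $\mu_n$ for the measure $\mu_{r_n}$ of $u^n$, and $G_n$ for its function $G$. By \eqref{mono}, $\mu_n(B_L)\le CL$ for $L\le t_n$. By Theorems \ref{A:var} and \ref{A:jac} we may assume, and always do, that $\mu_n\rightharpoonup\mu$ and $\curl j_n\to2\pi\Gamma$ on $\R^3$.

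\begin{lemma}\label{lem:conv}
In the sense of distributions,
\[
j_n\to j_\infty(x):=\frac12\int d\Gamma(y)\times\frac{x-y}{|x-y|^3}.
\]
The measure $\mu$ has no absolutely continuous part. Locally uniformly off $\supp\mu$, we have $|w_n|\to1$, $j_n\to j_\infty$ and $T_n\to T_\infty:=\frac12|j_\infty|^2I-j_\infty\otimes j_\infty$.
\end{lemma}

\begin{proof}
Write a test field as $\xi=\curl A+\nabla b$, with $A=(-\Delta)^{-1}\curl\xi$ and $b=\Delta^{-1}\dive\xi$. At infinity $|A|+|b|+|x||\nabla A|\le C|x|^{-2}$. Let $\chi_n$ be a standard cutoff between $B_{t_n/8}$ and $B_{t_n/4}$. Since $\dive j_n=0$ and $\int_{B_{t_n}}|j_n|\le Ct_n^{5/2}$,
\[
\int j_n\cdot\xi=\int\curl j_n\cdot\chi_nA+O(t_n^{-1/2}).
\]
Theorem \ref{A:jac} applies to $w_n(L_n\cdot)$ for any choice of $1\le L_n\le t_n$. Hence $|\int\curl j_n\cdot Y(x/L)|\le CL\|Y\|_{C^1}$ for $Y\in C_c^1(B_1)$, uniformly in $1\le L\le t_n$. In a dyadic decomposition of $\chi_nA$, the piece at scale $2^l$ therefore contributes at most $C2^{-l}$. By dominated convergence, $\int j_n\cdot\xi\to2\pi\int A\cdot d\Gamma=\int j_\infty\cdot\xi$.

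On small balls away from the support of the limit varifold, $|w_n|\ge\frac12$ for large $n$. Let $\varphi_n$ be the phase of $w_n$ there. Lemma \ref{lem:reg} gives $|\nabla\varphi_n|^2+r_n^2V_n+r_n|\nabla V_n|\le Ct_n$. Thus $r_nV_n$, $\nabla V_n$, $\Delta\varphi_n$ and $\nabla\varphi_n-j_n$ all tend to zero locally uniformly. So $\nabla\varphi_n$ is a harmonic field up to a uniformly small error, and its convergence in distributions is locally uniform. The remaining assertions follow.
\end{proof}

If $\mu(B_L)/L$ is independent of $L$, the monotonicity formula for stationary varifolds and the lower density bound show that $\mu$ is a finite cone. As $\Gamma$ is an integral cycle supported in $\supp\mu$, we then have
\begin{equation}\label{cone}
\mu=\sum_{i=1}^N\theta_i\,\Ha\mres\R_+p_i,\qquad\Gamma=\sum_{i=1}^Nd_i\,p_i\,\Ha\mres\R_+p_i ,
\end{equation}
with distinct $p_i\in\Sp^2$, $\theta_i\in\{1\}\cup[2,\infty)$, $d_i\in\mathbb Z$, $\sum\theta_ip_i=0$ and $\sum d_i=0$. By Lemma \ref{lem:conv}, $d_i$ is the degree of $w_n$ around $\R_+p_i$ for large $n$. Define
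\[
\W:=-\sum_{i\ne l}d_id_l\log|p_i-p_l|,
\]
where the sum is over ordered pairs. Let $\nabla_i\W$ be its gradient in $p_i\in\Sp^2$. We call the cone an \emph{equilibrium} if all these gradients vanish.

For a solution $u$ and a smooth $0$-homogeneous function $\chi$, let
\[
F_\chi(t):=\frac1r\int_{B_{2r}\setminus B_r}\chi\,T(u)\frac x{|x|}\,dx,\qquad r=e^t.
\]

\begin{proposition}\label{prop:force}
Let a blow-down sequence have the limit \eqref{cone}, where we also allow terms with $\theta_i=d_i=0$. Let $\chi$ be $1$ near $p_i$ and $0$ near the other $p_l$. Then the functions $F_\chi$ of the solutions $u^n$ satisfy
\[
\frac{F_\chi(t_n)}{\pi t_n}\to\theta_ip_i,\qquad\frac{F_\chi'(t_n)}\pi\to d_i^2p_i+\nabla_i\W .
\]
\end{proposition}

\begin{proof}
Any weak limit of $T_n/(\pi t_n)$ is divergence-free and has the form $A\mu$, with $A$ bounded and symmetric. The potential bound in Theorem \ref{A:var} gives $\operatorname{tr}A=1$. Test with $(\nu\cdot x)Y(x)$, where $\nu\perp p_i$ and $Y$ is supported away from the other half-lines. This gives $A\nu=0$ on $\R_+p_i$. So $A=p_i\otimes p_i$ there, which proves the first limit.

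Since $\dive T=0$, we have $\frac d{d\sigma}\int_{S_\sigma}\chi Tx/|x|=\int_{S_\sigma}T\nabla\chi$. By Lemma \ref{lem:conv} and homogeneity,
\[
F_\chi'(t_n)=\int_1^2\sigma\int_{S_\sigma}T_n\nabla\chi\,d\sigma\to\int_{\Sp^2}T_\infty\nabla\chi,\qquad\text{where}\quad j_\infty=\sum_l\frac{d_l\,p_l\times x}{2|x|(|x|-p_l\cdot x)}.
\]
Off the cone, the rows of $T_\infty$ are divergence-free and homogeneous of degree $-2$. Their tangential parts are thus divergence-free on $\Sp^2$. So the last integral equals $-\int_{C_\delta}T_\infty n$, where $C_\delta$ is the circle of small geodesic radius $\delta$ about $p_i$ and $n$ is its conormal pointing away from $p_i$.

Write the points of $C_\delta$ as $\cos\delta\,p_i+\sin\delta\,\nu$, with $\nu$ a unit vector orthogonal to $p_i$. Then $n=-\sin\delta\,p_i+\cos\delta\,\nu$, and
\[
j_\infty=\lambda\,p_i\times\nu+b+O(\delta),\qquad\lambda:=\frac{d_i}2\cot\frac\delta2,\qquad b:=\sum_{l\ne i}\frac{d_l\,p_l\times p_i}{|p_l-p_i|^2}.
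\]
Hence $T_\infty n=\frac12\lambda^2n-\lambda\,p_i\times b+O(1)$. The circle has length $2\pi\sin\delta$, and the mean of $n$ on it is $-\sin\delta\,p_i$. Letting $\delta\to0$, we find that the integral is $\pi d_i^2p_i+2\pi d_i\,p_i\times b$. Finally,
\begin{equation}\label{gradW}
2d_i\,p_i\times b=2\sum_{l\ne i}d_id_l\frac{p_l-(p_l\cdot p_i)p_i}{|p_l-p_i|^2}=\nabla_i\W .\qedhere
\end{equation}
\end{proof}

\subsection{Evolution of the directions}
Let $u$ be an entire solution with $E(u,B_r)=O(r\log r)$. For $r=\exp(e^\tau)$ put
\[
Y(\tau):=\Big(\mu_r,\ \frac1{2\pi}\curl j(u(r\cdot))\Big).
\]
For large $\tau$ this is a continuous curve in a compact metrizable set of distributions. Its limit set $\B$ as $\tau\to\infty$ is compact and connected. We call the elements of $\B$ the \emph{blow-downs} of $u$.

\begin{lemma}\label{lem:flow}
Let $\tau_n\to\infty$ and $Y(\tau_n)\to Y_0$. Suppose that all blow-downs in a neighborhood of $Y_0$ are cones with the same number $N$ of half-lines, all of the same density $\theta$. Then the degrees of $Y_0$ satisfy $d_i^2=\theta$. Moreover, for some $\sigma_0>0$ and uniformly for $\sigma\in[0,\sigma_0]$, $Y(\tau_n+\sigma)$ converges to the cone obtained from $Y_0$ by moving its directions for time $\sigma$ along the flow $\theta\dot p_i=\nabla_i\W$.
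\end{lemma}

\begin{proof}
Fix cutoffs $\chi_i$ for the directions of $Y_0$, as in Proposition \ref{prop:force}. Choose a closed neighborhood $\mathcal U$ of $Y_0$ so small that the same cutoffs serve for every blow-down in $\mathcal U$, and that all these blow-downs have the degrees of $Y_0$. The latter is possible because degrees are integers.

Put $y_i(\tau):=F_{\chi_i}(e^\tau)/(\pi e^\tau)$, so that $\dot y_i=F_{\chi_i}'/\pi-y_i$. Apply Proposition \ref{prop:force} along arbitrary subsequences. As $\tau\to\infty$ subject to $Y(\tau)\in\mathcal U$, we find that $|y_i|\to\theta$, that $Y(\tau)$ is at distance $o(1)$ from the cone with directions $\hat y_i:=y_i/|y_i|$, and that
\[
\dot y_i=(d_i^2-\theta)\hat y_i+\nabla_i\W(\hat y)+o(1).
\]
In particular $\dot y_i$ is bounded. So there is $\sigma_0>0$ such that $Y$ stays in $\mathcal U$ on $[\tau_n,\tau_n+\sigma_0]$ for large $n$. Integrating the radial part of the equation over this interval gives $d_i^2=\theta$. The tangential part and Gronwall's lemma give the convergence.
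\end{proof}

If $\mu_r$ converges, the flow in Lemma \ref{lem:flow} must be stationary. This gives the following.

\begin{corollary}\label{cor:eq}
Suppose that an entire solution has $\mu_r\rightharpoonup\sum_{i=1}^N\Ha\mres\R_+p_i$, with distinct $p_i\in\Sp^2$. Then each of its blow-downs is an equilibrium with degrees $d_i=\pm1$ and $\sum d_i=0$.
\end{corollary}

When convergence is not known, we use $\W$ as a Lyapunov function.

\begin{lemma}\label{lem:lyap}
Let $\B_0\ne\emptyset$ be a relatively open subset of $\B$ consisting of cones with $N$ half-lines of density one. Suppose that $\W|_{\B_0}$ extends to a continuous function $\B\to[-\infty,\infty]$ that is infinite off $\B_0$. Suppose also that $\W$ takes finitely many values on the equilibria in $\B_0$. Then $\B=\B_0$, and all blow-downs are equilibria.
\end{lemma}

\begin{proof}
Extend $\arctan\W$ continuously from $\B$ to the ambient compact space, and let $\omega(\tau)$ be its value at $Y(\tau)$. The limit set of $\omega$ is the interval $\arctan\W(\B)$.

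Suppose that some element of $\B_0$ is not an equilibrium. By Lemma \ref{lem:flow} the interval is then nondegenerate. Take interior points $c'<c$ such that $c$ is not the value of an equilibrium. There are intervals $[a_n,b_n]$ with $a_n\to\infty$ on which $\omega\le c$, and with $\omega(a_n)=c$ and $\omega(b_n)=c'$. Along a subsequence, $Y(a_n)$ tends to an element of $\B_0$ that is not an equilibrium. By Lemma \ref{lem:flow}, $\omega(a_n+\cdot)$ converges uniformly on $[0,\sigma_0]$ to a strictly increasing function starting at $c$. For large $n$ this forces $b_n>a_n+\sigma_0$ and $\omega(a_n+\sigma_0)>c$, a contradiction.

So $\B_0$ consists of equilibria. The connected set $\W(\B)$ is then finite, hence a single real number, and $\B=\B_0$.
\end{proof}

\subsection{Planar equilibria}
The next proof combines two known observations. Vortices of each sign in an equilibrium form a Calogero-Moser equilibrium (see \cite{LY24}), and real Calogero-Moser equilibria are unique by convexity \cite{Mul10}.

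\begin{lemma}\label{lem:planar}
An equilibrium with coplanar half-lines, $d_i=\pm1$ and $\sum d_i=0$ has $N=2k$ half-lines, which form a rotated copy of $X_k$ with alternating degrees.
\end{lemma}

\begin{proof}
We may assume that $p_i=(\cos\vartheta_i,\sin\vartheta_i,0)$. Let $k$ be the number of points of each sign, and define
\[
h(\vartheta):=\frac12\sum_ld_l\cot\frac{\vartheta-\vartheta_l}2,\qquad H_{\pm1}(\vartheta):=\frac14\sum_{d_l=\pm1}\sin^{-2}\frac{\vartheta-\vartheta_l}2 .
\]
The condition $\nabla_i\W=0$ says that the Laurent series of $h$ in $y=\vartheta-\vartheta_i$ has no constant term:
\[
h=d_i/y+a_1y+a_2y^2+\dots
\]
So $h^2-H_1-H_{-1}$ is entire and periodic. It tends to $0$ as $\operatorname{Im}\vartheta\to\pm\infty$ because $\sum d_l=0$, and hence it vanishes. Since $h'=H_{-1}-H_1$, we get $2H_{d_i}=h^2-d_ih'$. The coefficient of $y$ on the right is $2d_ia_2-2d_ia_2=0$.

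This means that the $k$ angles of each sign form a critical point of $\sum_{i\ne l}\sin^{-2}\frac{\vartheta_i-\vartheta_l}2$. On the convex set $\{\vartheta_1<\dots<\vartheta_k<\vartheta_1+2\pi\}$ this function is strictly convex modulo rotations, and regular polygons are critical. So both families are regular polygons, and
\[
h=\tfrac k2\cot\tfrac k2(\vartheta-\vartheta_+)-\tfrac k2\cot\tfrac k2(\vartheta-\vartheta_-)
\]
for some $\vartheta_\pm$. The constant term at $\vartheta_+$ vanishes only if $\vartheta_+-\vartheta_-\equiv\pi/k$ modulo $2\pi/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
$(i)$ Proposition \ref{prop:exist} and Section \ref{sec:energy} show that $(c)$ implies $(a)$. Under $(a)$, Theorem \ref{A:var} gives $\mu\ge\Ha\mres X$ for every blow-down, while $\mu(B_L)=NL$ for all $L$. Thus $(b)$ holds. Corollary \ref{cor:eq} and Lemma \ref{lem:planar} show that $(b)$ implies $(c)$.

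$(ii)$ Every blow-down is a cone \eqref{cone} with $\sum\theta_i=4$. Three distinct half-lines of densities $2,1,1$ cannot satisfy $\sum\theta_ip_i=0$. So a blow-down is either a line of density $2$, or belongs to the relatively open set $\B_0$ of cones with four half-lines of density one. If $\B_0$ were empty, Lemma \ref{lem:flow} would give $d_i^2=2$. Hence $\B_0\ne\emptyset$.

On $\B_0$ the same lemma lets us label the directions so that $d_1=d_2=1$ and $d_3=d_4=-1$. Put $a=|p_1-p_2|$, $b=|p_1-p_3|$ and $c=|p_1-p_4|$. Since $\sum p_i=0$, complementary pairs of directions are at equal distances, and
\[
a^2+b^2+c^2=8,\qquad\W=4\log(bc/a).
\]
If such cones converge to a line, one of $a,b,c$ tends to $0$ and the others tend to $2$. The limit has $\Gamma\ne0$ exactly when $a\to0$. So $\W$ extends continuously to $\B$, with value $+\infty$ on lines with $\Gamma\ne0$ and $-\infty$ on lines with $\Gamma=0$.

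At an equilibrium in $\B_0$, formula \eqref{gradW} with $i=1$ and $p_2=-p_1-p_3-p_4$ shows that $(a^{-2}+b^{-2})p_3+(a^{-2}+c^{-2})p_4$ is a multiple of $p_1$. The four directions are therefore coplanar. By Lemma \ref{lem:planar} they form a copy of $X_2$ with alternating degrees, on which $\W=0$. Lemma \ref{lem:lyap} completes the proof.
\end{proof}

\section{Uniqueness in the symmetry class}\label{sec:unique}

\begin{proof}[Proof of Theorem \ref{main}$(iii)$]
Let $u$ be such a solution. We show that it belongs to $\mathcal C$ after a change of signs of its components.

\textbf{Step 1: the phase at infinity.} As in the previous proof, $\mu_r\rightharpoonup\Ha\mres X_k$, and the degrees are $\pm1$. Write $u=\rho e^{i\varphi}$ on the simply connected set $\overline Q\setminus X_k$. By symmetry, $\varphi$ is a constant in $\pi\mathbb Z$ on the horizontal face. It is a constant in $\frac\pi2+\pi\mathbb Z$ on the union of the vertical faces, which is connected. The degree around an edge is $\pm2/\pi$ times the difference of these constants. Replacing $u$ by $\pm u$ or $\pm\overline u$, we may assume that they are $0$ and $\pi/2$.

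By Lemma \ref{lem:conv} and the formula for $j_\infty$, every sequence $\varphi(r_n\cdot)$ with $r_n\to\infty$ has a subsequence converging locally uniformly in $\overline Q\setminus X_k$. The limit is bounded, harmonic and $0$-homogeneous, with the same boundary values, so it is $\varphi_*$. Let $g:=\dist(\varphi,[0,\pi/2])$, extended to $\R^3\setminus X_k$ by even reflections. Since $0<\varphi_*<\pi/2$ in $Q$, the set $\{g>0\}\cap S_r$ has area $o(r^2)$.

\textbf{Step 2: a local bound.} We claim that
\begin{equation}\label{jensen}
g(x)\le g(y)+C(L,c)\qquad\text{if }|x-y|\le L\text{ and }|u(y)|\ge c>0.
\end{equation}
Folding onto $\overline Q$ does not increase distances, so we may take $x,y\in Q$. The function $t\mapsto u(y)\cdot u(y+t(x-y))$ is at least $c^2$ at $t=0$. It has a uniformly bounded holomorphic extension to a neighborhood of $[0,1]$ that depends only on $L$. By Montel's and Hurwitz's theorems, it has at most $C(L,c)$ zeros in $[0,1]$. On an interval without zeros, $\varphi$ varies by at most $\pi$. This proves \eqref{jensen}. In particular, $g$ is bounded on bounded sets.

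\textbf{Step 3: conclusion.} Let $I(r):=\int_{B_r}\rho^2|\nabla g|^2\le2E(u,B_r)$. In $Q\cap B_r$, test $\dive(\rho^2\nabla\varphi)=0$ with $(\varphi-\frac\pi2)^+-(-\varphi)^+$. This function is bounded and vanishes on the faces, and $\rho^2|\nabla\varphi|\le Cd_X$ near the edges. So for almost every $r$,
\begin{equation}\label{Ir}
I(r)^2=\Big(\int_{S_r}\rho^2g\,\partial_rg\Big)^2\le I'(r)\int_{S_r}g^2 .
\end{equation}

By Theorem \ref{A:var}, $\int_{B_{2R}}V^2\le CR$. Hence $\int_{S_r}V^2\le C$ for $r$ in a subset of $[R,2R]$ of measure at least $R/2$. We call these radii good. As $u$ is Lipschitz, for good $r$ the set $\{\rho\le\frac12\}\cap S_r$ is covered by a bounded number of unit disks. Merging them, we cover it by boundedly many disks $D_l$, with radii in $[1,C]$, whose doubles are disjoint.

Replace $g$ in each $D_l$ by an extension from $2D_l\setminus D_l$ with comparable Dirichlet integral. The new function $\hat g$ satisfies $\int_{S_r}|\nabla^\top\hat g|^2\le CI'(r)$ and vanishes outside a set of area $o(r^2)$. The Faber-Krahn inequality on the sphere gives $\int_{S_r}\hat g^2\le o(r^2)I'(r)$. By \eqref{jensen}, $\int_{D_l}g^2\le C+C\int_{2D_l\setminus D_l}g^2$. So \eqref{Ir} becomes
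\[
I^2\le o(r^2)(I')^2+CI'\qquad\text{at good radii.}
\]
If $I\not\equiv0$, it follows that $rI'/I\to\infty$ along good radii. Then $I(2R)/I(R)\to\infty$, contradicting $I(R)\le CR\log R$. Thus $g\equiv0$, and so $P_iu_i\ge0$. Neither component vanishes identically, since $\Z(u)=X_k$. Hence $u\in\mathcal C$ and $u=U_k$.
\end{proof}

\section{A continuum of solutions}\label{sec:family}

We construct the solutions of Theorem \ref{family} as limits of even solutions in balls. These are not known to minimize anything, so their energy at intermediate scales has to be controlled through Proposition \ref{prop:force}.

\subsection{Control of intermediate scales}
The first lemma uses a Hodge decomposition in the manner of \cite{BBO01}.

\begin{lemma}\label{lem:pot}
If a blow-down sequence has $\mu(B_{1/2})>0$, then $\liminf G_n'(t_n)>0$.
\end{lemma}

\begin{proof}
Let $M_n:=\int_{B_1}r_n^2V_n^2$. It is bounded by Theorem \ref{A:var}, and $M_n\le2G_n'(t_n)$ by \eqref{mono}. The field $\tilde j_n:=j_n/\max\{|w_n|^2,\frac14\}$ is curl-free where $|w_n|>\frac12$. Since $|\nabla w_n|\le Cr_n$, in $B_1$ we have
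\[
|\curl\tilde j_n|\le Cr_n^2V_n^2,\qquad|\tilde j_n-j_n|\le Cr_nV_n .
\]
Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. By Plancherel's theorem and $\dive j_n=0$,
\[
\|\chi\tilde j_n\|_{L^2}^2=\|\chi\curl\tilde j_n+\nabla\chi\times\tilde j_n\|_{\dot H^{-1}}^2+\|\dive(\chi(\tilde j_n-j_n))+\nabla\chi\cdot j_n\|_{\dot H^{-1}}^2 .
\]
By Lemma \ref{lem:conv}, $j_n/\sqrt{t_n}$ and $\tilde j_n/\sqrt{t_n}$ tend weakly to zero in $L^2(B_1)$. This space embeds compactly in $\dot H^{-1}(\R^3)$, so the terms containing $\nabla\chi$ have norm $o(\sqrt{t_n})$. The divergence term has bounded norm.

Integrating \eqref{mono} with center $x\in B_1$ gives $\int_{B_2(x)}r_n^2V_n^2(y)|x-y|^{-1}dy\le Ct_n$. Hence $\|\chi\curl\tilde j_n\|^2_{\dot H^{-1}}\le Ct_nM_n$. Finally, $|\nabla w_n|^2\le|\tilde j_n|^2+|\nabla|w_n||^2+Cr_n^2V_n^2$, and the last two terms have bounded integrals by Theorem \ref{A:var}. Altogether, $\mu(B_{1/2})\le C\liminf M_n$.
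\end{proof}

Call a direction \emph{special} if it is vertical, or if it is horizontal and lies in a mirror. Call a cone special if all its directions are. Suppose that a cone \eqref{cone} is a limit of even solutions. Then $d_i=0$ whenever $p_i$ lies in a mirror, because the reflection preserves the solutions and reverses small circles around $\R_+p_i$.

The measure $\mu$ is also invariant under the group of order $4k$ generated by the reflections across the mirrors and across $\{z=0\}$. A non-special direction has an orbit of $2k$ or $4k$ points, and every orbit has at least two points. Since $\theta_i\in\{1\}\cup[2,\infty)$, we obtain:
\begin{equation}\label{orbits}
\parbox{0.85\textwidth}{if $\sum\theta_i<2k+2$, then the cone is special, or it is a single orbit of $2k$ half-lines of density one.}
\end{equation}

\begin{lemma}\label{lem:special}
Let $\lambda>1$ and $t_n\to\infty$. Let $u^n$ be even solutions in $B_{\exp(\lambda t_n)}$ with $|u^n|\le1$ and $C^{-1}t\le G_n(t)\le Ct$ on $[t_n,\lambda t_n]$. Then, along a subsequence, there are $s_n$ with $s_n/t_n\to\sigma\in(1,\lambda)$ such that the blow-down sequence $(u^n,e^{s_n})$ converges to a cone that is not special.
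\end{lemma}

\begin{proof}
Suppose not. Fix a compact interval $J\subset(1,\lambda)$ with nonempty interior. By Lemma \ref{lem:pot}, there is $c>0$ with $G_n'\ge2c$ on $t_nJ$ for large $n$. By Helly's theorem we may assume that $G_n(\sigma t_n)/t_n\to\Phi(\sigma)$ on $J$, with $\Phi$ nondecreasing. For each special direction $p$, fix $\chi_p$ equal to $1$ near $p$ and to $0$ near the other special directions. Let $H_n:=\sum_pp\cdot F_{\chi_p}$, computed for $u^n$.

Suppose that $s_n/t_n$ tends to an interior continuity point of $\Phi$. Then $G_n(s_n+L)-G_n(s_n)=o(t_n)$ for every $L$. So every limit of $(u^n,e^{s_n})$ is a cone. By assumption it is special, and its degrees vanish. Proposition \ref{prop:force} gives
\begin{equation}\label{GH}
H_n(s_n)=G_n(s_n)+o(t_n),\qquad H_n'(s_n)\to0 .
\end{equation}
Fix such a continuity point $\sigma_0$. The second relation holds along every subsequence with $s_n/t_n\to\sigma_0$. Hence there is $\delta>0$ such that $|H_n'|\le c$ on $[\sigma_0t_n,(\sigma_0+\delta)t_n]\subset t_nJ$ for large $n$. Take another continuity point $\sigma_1\in(\sigma_0,\sigma_0+\delta)$. Between $\sigma_0t_n$ and $\sigma_1t_n$, the function $G_n-H_n$ increases by at least $c(\sigma_1-\sigma_0)t_n$. This contradicts the first relation in \eqref{GH}.
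\end{proof}

\subsection{Solutions in \texorpdfstring{$B_R$}{BR} and their limits}

\begin{proposition}\label{prop:ball}
For $a\in[0,1)$ and large $R$, there is an even solution in $B_R$ with $|u|\le1$, $u(0)=a$ and $E(u,B_R)\le2k\pi R\log R+CR$.
\end{proposition}

\begin{proof}
With $\zeta$ as in Section \ref{sec:model}, let $Z=e^{i(\zeta-\pi/(2k))}$, a stereographic coordinate on $\Sp^2$. For $\alpha\in[0,\pi/2]$ put
\[
\psi_\alpha:=e^{-2i\alpha}\frac{Z^k-e^{2i\alpha}}{Z^k-e^{-2i\alpha}},\qquad g_\alpha:=\min\{1,R\delta_\alpha\}\frac{\psi_\alpha}{|\psi_\alpha|},
\]
where $\delta_\alpha$ is the spherical distance from $\{Z^k=e^{\pm2i\alpha}\}$. We regard $g_\alpha$ as a map on $S_R$. It is even and depends continuously on $\alpha$ in the uniform norm.

Uniformly in $\alpha$, we have $|\nabla\arg\psi_\alpha|\le C/\delta_\alpha$ on $\Sp^2$, and $(CR)^{-1}\le|\psi_\alpha|\le CR$ on $\{R\delta_\alpha\ge1\}$. The degree of $\psi_\alpha$ is at most $k$, so conformal invariance gives
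\begin{equation}\label{bdry}
\int_{S_R}\frac12|\nabla^\top g_\alpha|^2+\frac{(1-|g_\alpha|^2)^2}4\le2k\pi\log R+C .
\end{equation}
Since $\psi_0=1$ and $\psi_{\pi/2}=-1$, we can prolong the path linearly to the constants $1$ and $-1$ with bounded energy. We then mollify with a sufficiently concentrated rotation-invariant kernel. This gives a continuous path $g^\sigma$, $\sigma\in[0,1]$, of smooth even maps from $1$ to $-1$, which satisfy $|g^\sigma|\le1$ and \eqref{bdry}.

Let $K$ be the set of even $w\in C(\overline{B_R};\C)$ with $|w|\le1$. Let $\mathcal T(\sigma,w)$ be the solution $y$ of
\[
-\Delta y+2y=(3-|w|^2)w\ \text{ in }B_R,\qquad y=g^\sigma\ \text{ on }S_R .
\]
The right-hand side has modulus at most $2$, so $y\in K$. Theorem \ref{A:cont} gives a connected set of pairs $(\sigma,u)$ joining $\sigma=0$ to $\sigma=1$, where $u\in K$ solves \eqref{GL} with datum $g^\sigma$. By the Pohozaev inequality in \eqref{mono}, all these solutions satisfy the energy bound, and $u\equiv1$ at $\sigma=0$ and $u\equiv-1$ at $\sigma=1$. Since $u(0)$ is real, it takes the value $a$ somewhere on this set.
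\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Let $u^R$ be given by Proposition \ref{prop:ball}, and let $G_R$ be its function $G$. A subsequence converges in $C^2_{\rm loc}$ to an even entire solution $u$ with $u(0)=a$.

\textbf{Step 1: upper bound.} Fix $\Lambda\in(2k,2k+2)$. We claim that there is $t_\Lambda$, independent of $R$, such that $G_R(t)\le\pi\Lambda t$ for $t_\Lambda\le t\le\log R$.

For large $R$ the inequality is strict at $t=\log R$. So if the claim fails, there are $R_n$ and $t_n\to\infty$ such that it holds on $[t_n,\log R_n]$ with equality at $t_n$. By monotonicity, $\pi\Lambda t_n\le2k\pi\log R_n+C$. With $\lambda=\sqrt{\Lambda/(2k)}$ we get $\lambda t_n\le\log R_n$ for large $n$, and
\[
2k<\frac\Lambda\lambda\le\frac{G_{R_n}(t)}{\pi t}\le\Lambda\qquad\text{on }[t_n,\lambda t_n].
\]
By \eqref{orbits}, every cone arising at these scales is special, contrary to Lemma \ref{lem:special}. This proves the claim. Hence $u$ satisfies $\limsup G(t)/(\pi t)\le2k$.

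\textbf{Step 2: lower bound.} Since $|u(0)|<1$, the origin is in the support of every blow-down by Theorem \ref{A:var}. So $\ell:=\liminf G(t)/(\pi t)>0$. Suppose that $\ell<2k$. Choose $\lambda>1$ with $\lambda\ell<2k$, and $t_n\to\infty$ with $G(\lambda t_n)/(\pi\lambda t_n)\to\ell$. By monotonicity, $G(t)/(\pi t)\le\lambda\ell+o(1)$ on $[t_n,\lambda t_n]$. Again \eqref{orbits} contradicts Lemma \ref{lem:special}. Thus $E(u,B_r)\sim2k\pi r\log r$.

\textbf{Step 3: the blow-down.} All blow-downs are now cones with $\sum\theta_i=2k$. The non-special ones form a relatively open set $\B_0$, which is nonempty by Lemma \ref{lem:special}. By \eqref{orbits} and Lemma \ref{lem:flow}, each is an orbit of $2k$ half-lines of density one and degrees $\pm1$. These half-lines do not lie in mirrors. So they are horizontal, with alternating degrees and angles
\[
\frac\pi{2k}\pm\beta+\frac{2\pi l}k,\qquad0<\beta<\frac\pi k .
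\]
For such a cone, $\W=2k\log\sin k\beta+\mathrm{const}$. Thus $\W$ extends continuously by $-\infty$ to the special cones, and the only equilibria have $\beta=\pi/(2k)$. Lemma \ref{lem:lyap} gives $\mu_r\rightharpoonup\Ha\mres X_k$.

\textbf{Step 4: non-congruence.} Let $\mathcal G$ be the group of isometries of $\R^3$ that preserve $|u|$. The sets $r^{-1}\{|u|\le\frac12\}$ converge to $X_k$. So the linear parts of elements of $\mathcal G$ preserve $X_k$, and they form a finite group. Moreover $\mathcal G$ contains no nontrivial translation, since $X_k$ is not invariant in any direction. Hence $\mathcal G$ is finite and has a fixed point. As $u$ is even, this point can only be the origin. So $a$ is the value of $|u|$ at the unique fixed point of $\mathcal G$, and this value is invariant under congruence.
\end{proof}

\appendix
\section{Appendix}

These are the quoted results, in the form in which we use them. The first is the clearing-out lemma of \cite{LR01,BBO01}.

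\begin{theorem}\label{A:clear}
There is $\eta_0>0$ with the following property. If $u$ solves \eqref{GL} in $B_R(x)\subset\R^3$, $R\ge2$, and $E(u,B_R(x))\le\eta_0R\log R$, then $|u(x)|>\frac12$.
\end{theorem}

In the next two statements $\ep_n\to0$ and
\[
\mu_n:=\frac1{\pi|\log\ep_n|}\Big(\frac12|\nabla w_n|^2+\frac{(1-|w_n|^2)^2}{4\ep_n^2}\Big)dx .
\]
The first is taken from \cite[Sections 1 and 2.1]{PS23} and builds on \cite{BBO01,BOS05}.

\begin{theorem}\label{A:var}
Let $w_n$ solve $-\ep_n^2\Delta w_n=w_n(1-|w_n|^2)$ in an open subset of $\R^3$, with $\mu_n$ locally bounded. Then $|\nabla|w_n||^2+\ep_n^{-2}(1-|w_n|^2)^2$ is bounded in $L^1_{\rm loc}$. Along a subsequence, $\mu_n\rightharpoonup\nu+h\,dx$, where $h\ge0$ is smooth and $\nu$ is the weight of a stationary rectifiable $1$-varifold. The density of $\nu$ is at least $1$ on its support, and lies in $\{1\}\cup[2,\infty)$ almost everywhere. For each $\beta\in(0,1)$, the sets $\{|w_n|\le\beta\}$ converge to $\supp\nu$ locally in the Hausdorff sense.
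\end{theorem}

The compactness of Jacobians is due to \cite{JS02,ABO05}.

\begin{theorem}\label{A:jac}
Let $w_n\in H^1(B;\C)$, where $B\subset\R^3$ is a ball, and let $\mu_n(B)$ be bounded. Then $\curl j(w_n)$ is precompact in the dual of $C^1_c(B)$ with the $C^1$ norm. Each limit is $2\pi\Gamma$, where $\Gamma$ is an integer rectifiable $1$-current without boundary in $B$. If also $\mu_n\rightharpoonup\mu$, then $\|\Gamma\|\le\mu$.
\end{theorem}

The last statement is the Leray-Schauder continuation principle \cite{LS34}, composed with a retraction onto a convex set.

\begin{theorem}\label{A:cont}
Let $K$ be a nonempty closed bounded convex subset of a Banach space. Let $\mathcal T:[0,1]\times K\to K$ be continuous with precompact image. Then $\{(\sigma,w):\mathcal T(\sigma,w)=w\}$ has a connected subset that meets both $\{\sigma=0\}$ and $\{\sigma=1\}$.
\end{theorem}

\end{document}
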